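\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\hj}{\hat{\jmath}}
\newcommand{\Ob}{\overline{\Omega}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Vortex dynamics through collisions]{Vortex dynamics through collisions and splittings for the complex Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

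\begin{abstract}
We study the Ginzburg-Landau equation with mixed Schr\"odinger and gradient flow dynamics in a bounded, simply connected planar domain. Assuming only that the initial energy is $O(|\log\e|)$, we derive the vortex motion law for all positive times. The vortices may have any degree. They solve an ODE except at finitely many times, at which they collide, split, or meet the boundary according to explicit selection rules. Under Neumann conditions, for almost every initial configuration of vortices of degree $\pm1$ and in the absence of a macroscopic initial phase, the limit is unique for all time. The main tools are a quantization inequality for the energy, obtained by averaging over very short time intervals, and a \L ojasiewicz argument for the limiting system.
\end{abstract}

\maketitle

\section{Introduction}

A damped planar superfluid is commonly described by an order parameter $u:\Omega\to\C$ that evolves by the complex Ginzburg-Landau equation
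\begin{equation}\label{cgl}
(\alpha_\e+i\beta)\,\p_t u=\Delta u+\frac1{\e^2}(1-|u|^2)u .
\end{equation}
This equation interpolates between the Gross-Pitaevskii equation ($\alpha_\e=0$) and the heat flow ($\beta=0$) of the energy
\[
E_\e(u)=\int_\Omega e_\e(u)\,dx,\qquad e_\e(u)=\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\e^2}.
\]
For small $\e$, the energy and the Jacobian $J(u)=\det\nabla u$ concentrate at \emph{vortices}. Friction and gyroscopic forces act on them with comparable strength when $\alpha_\e$ is of order $1/|\log\e|$.

The motion law in this regime was found formally by E \cite{E}. It was proved for well-prepared data by Miot \cite{Miot} and by Kurzke-Melcher-Moser-Spirn \cite{KMMS1}, building on the work of Colliander-Jerrard \cite{CJ} and Lin-Xin \cite{LX} on the undamped equation. Pinning and forcing were added in \cite{ST,Chu}. In their paper on the Landau-Lifshitz-Gilbert equation \cite{KMMS2}, Kurzke-Melcher-Moser-Spirn showed that a bounded excess energy is admissible in \eqref{cgl}. All of these results concern vortices of degree $\pm1$, and all of them end when two vortices collide or one reaches the boundary. Yet such events are how the equation sheds its vortices and most of its energy.

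More is known for the heat flow. After the first results of Lin \cite{Lin} and Jerrard-Soner \cite{JS1}, Bethuel-Orlandi-Smets \cite{BOS1,BOS2,BOS3} described the dynamics in the whole plane for all time under a logarithmic energy bound alone. Serfaty \cite{Se} continued the motion law past collisions in bounded domains, under stronger assumptions on the data. Here we obtain a complete description for \eqref{cgl} with any $\beta$, including the interaction with the boundary.

\subsection{Mathematical setting and results}

Let $\Omega\subset\R^2\simeq\C$ be smooth, bounded, and simply connected. We fix $\beta\in\R$ and $M>0$, write $L=\log\frac1\e$, and assume that
\begin{equation}\label{hyp}
\alpha_\e L\to\alpha_0\in(0,\infty),\qquad E_\e(u_\e^0)\le ML .
\end{equation}
We impose either the Dirichlet condition $u=g$, with $g\in C^\infty(\p\Omega;\mathbb S^1)$, or the Neumann condition $\p_\nu u=0$. We set $\sigma=1$ in the first case and $\sigma=-1$ in the second. Since \eqref{cgl} is a subcritical parabolic system with decreasing energy, it has a unique solution $u_\e\in C([0,\infty);H^1)$ with $u_\e(0)=u_\e^0$, which is smooth for $t>0$.

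Energy densities will converge weakly* as measures on $\Ob$. Jacobians will converge against \emph{admissible} test functions, meaning $C^\infty(\Ob)$ in the Dirichlet case and $C_0^\infty(\Omega)$ in the Neumann case.

Let $\Omega^N_*$ be the set of $N$-tuples of distinct points of $\Omega$. For $a\in\Omega_*^N$ and $d\in\Z^N$, let $W(a,d)$ be the renormalized energy and $j_*$ the supercurrent of the canonical harmonic map \cite{BBH}; both are recalled in section \ref{sec:W}. The limiting system is
\begin{equation}\label{ode}
\pi\left(\alpha_0d_n^2+i\beta d_n\right)\dot a_n=-\frac{\p W}{\p a_n}(a,d),\qquad n=1,\dots,N.
\end{equation}
Finally, put $\sigma_b=0$ for $b\in\Omega$ and $\sigma_b=\sigma$ for $b\in\p\Omega$.

\begin{theorem}\label{main}
Assume \eqref{hyp}. For every sequence $\e\to0$ there are a subsequence and times $0=T_0<T_1<\dots<T_k<T_{k+1}=\infty$, with $k\le M/\pi$, such that the following holds.
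\begin{enumerate}
\item For each interval $I_l=(T_l,T_{l+1})$ there are $N\ge0$, nonzero integers $d_1,\dots,d_N$, and a solution $a:I_l\to\Omega_*^N$ of \eqref{ode} such that, for every $t\in I_l$,
\begin{equation}\label{conv}
\frac{e_\e(u_\e(t))}{L}\to\pi\sum_{n=1}^Nd_n^2\delta_{a_n(t)},\qquad
J(u_\e(t))\to\pi\sum_{n=1}^Nd_n\delta_{a_n(t)} .
\end{equation}
The integers $Q_l=\sum_nd_n^2$ decrease strictly with $l$, and $E_\e(u_\e)-\pi Q_lL$ is bounded on compact subsets of $I_l$. Moreover, $\nabla u_\e-iu_\e j_*\to0$ in $L^2$ on compact subsets of $I_l\times\Omega$ that avoid the trajectories.

\item The trajectories have one-sided limits at $T_0,\dots,T_k$. For $l\ge1$ and $b\in\Ob$, let $S^-$ and $S^+$ be the sets of vortices that tend to $b$ as $t\nearrow T_l$ and $t\searrow T_l$, and let $D=\sum_{S^-}d_n$. Then $\sum_{S^+}d_n=D$ unless $\sigma_b=-1$, and in all cases
\begin{equation}\label{rules}
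\sum_{S^-}d_n^2\ \ge\ (1+\sigma_b)D^2\ \ge\ \sum_{S^+}d_n^2 .
\end{equation}
Each inequality is strict unless the set occurring in it is empty or is a single vortex at an interior point.

\item If in addition
\begin{equation}\label{nophase}
L^{-1/2}(iu_\e^0,\nabla u_\e^0)\to0\quad\text{in distribution},
\end{equation}
then $J(u_\e^0)\to\pi\sum_nd_n\delta_{a_n(0+)}$.
\end{enumerate}
\end{theorem}

In particular, vortices are never created from nothing at a positive time, and none enter through a Neumann boundary. A vortex of degree $\pm1$ cannot split. Condition \eqref{nophase} excludes a smooth phase with energy of order $L$, which is known to displace vortices in the heat flow \cite{BOS1}. It holds whenever $e_\e(u_\e^0)/L$ concentrates on a finite set, as in \cite{KMMS1,KMMS2}.

\begin{remark}
For $\beta=|d_n|=1$, the gyroscopic coefficient in \eqref{ode} agrees with \cite{Miot}. The additional factor $2$ in \cite[Theorem 1.2]{KMMS2} appears to be a misprint.
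\end{remark}

As in \cite{Se}, we regard \eqref{cgl} as a perturbed elliptic equation and show that a cluster with $(\sum d_n)^2\ne\sum d_n^2$ forces rapid dissipation. This algebraic condition is also central in \cite{CM,BOS2}. Two new difficulties arise when $\beta\neq0$.

The first was pointed out in \cite{KMMS2}: the right hand side of \eqref{cgl} is not small in $L^2$, even during regular motion. However, the large terms are time derivatives. We average over an interval so short that $u_\e$ hardly changes, but long enough for these terms to be controlled by the dissipation. This yields a bound for the distance from the energy to $\pi L\Z$ (Theorem \ref{gap}).

The second is that collisions and splittings with $(\sum d_n)^2=\sum d_n^2$ cost no energy at leading order, so the energy does not bound their number. For the heat flow, clusters are controlled by a virial identity, and the gyroscopic term destroys that identity. We exclude such events by a holomorphic change of variables and a \L ojasiewicz inequality (Theorem \ref{odethm}).

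\subsection{Prediction from the initial data}

Let $a^0\in\Omega_*^N$ and $d^0\in\{\pm1\}^N$. We define the \emph{annihilation flow} as follows. Solve \eqref{ode} up to the maximal time. If this time is finite, then the positions converge (Theorem \ref{odethm}). Replace each group with a common interior limit by one vortex carrying the total degree, delete the vortices of degree zero and those on the boundary, and restart. Every restart lowers $N$, so the flow is global.

We call $(a^0,d^0)$ \emph{regular} if all interior groups that occur have total degree $0$ or $\pm1$ and, in the Dirichlet case, all boundary groups have total degree $0$.

\begin{theorem}\label{unique}
Assume \eqref{hyp}, \eqref{nophase}, and $J(u_\e^0)\to\pi\sum_nd_n^0\delta_{a_n^0}$. If $(a^0,d^0)$ is regular, then \eqref{conv} holds for the entire family, with $(a,d)$ the annihilation flow, at every $t>0$ other than the restart times.

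In the Neumann case, for every $N$ and $d^0\in\{\pm1\}^N$, almost every $a^0$ is regular. If $N\le5$, then every $a^0$ is regular.
\end{theorem}

The excess energy may be any multiple of $L$ here, so the data may contain vortex pairs that the limiting Jacobian does not see. They have no effect on the limit.

\section{Mathematical tools}

\subsection{Notation}

We write $(z,z')=z\cdot z'=\re(z\bar z')$, $\nabla^\perp=i\nabla$, $\rho(x)=\dist(x,\p\Omega)$, and $\|\cdot\|_p$ for the $L^p$ norm. Balls are intersected with $\Omega$. The parameter $\e$ is always small, and we often omit it from the notation. The letters $C,c$ denote positive constants independent of $\e$.

Several arguments concern sequences. We suppress the index and write $A\ll B$ for $A/B\to0$. We pass to subsequences along which all ratios of the finitely many lengths involved converge in $[0,\infty]$. In these arguments, constants may depend on the sequence.

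\subsection{Energy density, supercurrent, and the Jacobian}

Let $w=1-|u|^2$, $P=w^2/4\e^2$, and $f=\Delta u+\e^{-2}wu$, and define
\[
j=(iu,\nabla u),\quad p=(u_t,\nabla u),\quad V=(iu_t,\nabla u),\quad \T=\nabla u\otimes\nabla u-e\,\mathrm{Id}.
\]
For a solution of \eqref{cgl}, direct computation gives
\begin{align}
\div j&=(iu,f)=\alpha(iu,u_t)-\tfrac\beta2w_t, \label{mass}\\
\div\T&=(f,\nabla u)=\alpha p+\beta V, \label{stress}\\
\p_tj&=2V+\nabla(iu,u_t),\qquad \p_tJ=\curl V, \label{current}\\
\p_te&=\div p-\alpha|u_t|^2. \label{energy}
\end{align}
The first equalities in \eqref{mass} and \eqref{stress} hold for any map. We write $E(t)=E_\e(u(t))$ and $\D=\alpha\|u_t\|_2^2=-E'$. At all times,
\begin{equation}\label{basic}
\|w\|_2\le C\e\sqrt L,\quad \|u\|_4\le C,\quad \|j\|_{4/3}\le C\sqrt L,\quad \|p\|_1+\|V\|_1\le CL\sqrt\D .
\end{equation}

We use the following consequence of the Jacobian estimate of Jerrard-Soner \cite[Theorem 2.1]{JS2}. There is $\gamma_0\in(0,\frac14)$ such that, with
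\[
h=\e^{\gamma_0},
\]
every bounded open $U\subset\R^2$, $v\in H^1(U;\C)$, and $\zeta\in C^{0,1}_0(U)$ satisfy
\begin{equation}\label{JS}
\left|\int_U\zeta J(v)\right|\le \frac CL\|\zeta\|_\infty\int_Ue(v)+Ch^6\|\zeta\|_{C^{0,1}}(1+|U|)\Big(1+\int_Ue(v)\Big).
\end{equation}
In the Dirichlet case we extend $u$ to a neighborhood of $\Ob$ by a fixed smooth $\mathbb S^1$-valued map. Thus \eqref{JS} applies to all admissible test functions. The next lemma is a quantitative version, without the sharp constant, of the product estimate of Sandier-Serfaty \cite{SS}.

\begin{lemma}\label{velocity}
For admissible vector fields $X$ and $0\le t_1<t_2\le t_1+1$,
\[
\left|\int_{t_1}^{t_2}\!\!\int_\Omega X\cdot V\right|\le C\|X\|_\infty\int_{t_1}^{t_2}\sqrt\D\,dt+Ch^2\|X\|_{C^1}.
\]
\end{lemma}

\begin{proof}
Introduce the time $\tau=\int_{t_1}^t\sqrt\D+h^2\frac{t-t_1}{t_2-t_1}$. It ranges over $[0,\ell]$, where $h^2\le\ell\le C\sqrt L$. The map $v(\tau)=u(t)$ satisfies $\|v_\tau\|_2^2\le CL$. Extend it to $[-\ell,2\ell]$ by its end values, and let $\chi(\tau)$ be a cut-off function in this interval, equal to $1$ on $[0,\ell]$.

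The integral of $X_1V_1$ equals the integral of $\chi X_1$ times the Jacobian of $v$ in the variables $(\tau,x_1)$. Apply \eqref{JS} for each $x_2$ and integrate. As the space-time energy of $v$ is at most $C\ell L$, we obtain the bound $C\ell\|X\|_\infty+Ch^4L^2\|X\|_{C^1}$. The other component is treated in the same way.
\end{proof}

\subsection{Renormalized energy}\label{sec:W}

Let $\Phi$ be a conformal map of $\Omega$ onto the unit disk. It is smooth up to the boundary. Define $G$ and $H$ by
\[
G(x,y)=-\log|\Phi(x)-\Phi(y)|-\sigma\log|1-\Phi(x)\overline{\Phi(y)}|=-\log|x-y|+H(x,y).
\]
Then $-\Delta_xG=2\pi\delta_y$. If $\sigma=-1$, then $G$ vanishes on the boundary. If $\sigma=1$, then $\p_\nu G=-|\Phi'|$ and $\int_{\p\Omega}G|\Phi'|=0$. Furthermore,
\begin{equation}\label{green}
|\nabla_xG|\le\frac C{|x-y|},\qquad H(x,y)=-\sigma\log\big(|x-y|+\rho(x)+\rho(y)\big)+O(1).
\end{equation}
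Let $\psi_0=0$ if $\sigma=-1$. Otherwise let $\psi_0$ be harmonic with $\p_\nu\psi_0=(ig,g')-|\Phi'|\deg g$, where $g'$ is the tangential derivative. We set $j_*=\nabla^\perp(\psi_0-\sum_nd_nG(\cdot,a_n))$ and
\[
W(a,d)=\pi\sum_{m\ne n}d_md_nG(a_m,a_n)+\pi\sum_nd_n^2H(a_n,a_n)-2\pi\sum_nd_n\psi_0(a_n).
\]
Up to a constant this is the usual renormalized energy. We use the formula for arbitrary total degree, and write $\p_n=\p/\p a_n$.

For a vector field $v$, put $\T[v]=v\otimes v-\frac12|v|^2\mathrm{Id}$. Suppose that $\Psi=D\log|x-b|+\Psi^b$ with $\Psi^b$ harmonic in a disk about $b$, and that $X$ is supported in this disk and constant near $b$. Integration by parts gives
\begin{equation}\label{force}
\int\T[\nabla^\perp\Psi]:\nabla X=2\pi D\,\nabla\Psi^b(b)\cdot X(b).
\end{equation}
For $\nabla^\perp\Psi=j_*$ and $b=a_n$, the right hand side is $-\p_nW\cdot X(a_n)$.

Now consider a sequence of configurations with fixed degrees. A \emph{blow-up at scale $s\ll1$} is the limit, along a subsequence, under the maps $x\mapsto(x-x_0)/s$, where $x_0$ is one of the points $a_n$. The domain converges to a plane or an open half-plane $\Pi$, and each $a_n$ converges to a point of $\overline\Pi$ or to infinity. Let $D_b$ be the sum of the degrees arriving at $b\in\overline\Pi$. By the formula for $G$, the field $sj_*(x_0+s\,\cdot)$ converges to $\nabla^\perp\Psi$, where
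\begin{equation}\label{Psi}
\Psi(x)=\sum_bD_b\big(\log|x-b|+\sigma\log|x-b^*|\big).
\end{equation}
Here $b^*$ is the reflection of $b$ in $\p\Pi$, and these terms are absent if $\Pi=\R^2$. The blow-up is \emph{balanced} if $F_b:=D_b\nabla\Psi^b(b)=0$ for all $b\in\Pi$.

For a set $S$ of indices and a point $b\in\Ob$, we write
\[
\Gamma(S,b)=(1+\sigma_b)\Big(\sum_Sd_n\Big)^2-\sum_Sd_n^2 .
\]

\begin{lemma}\label{cluster}
Consider sequences $a\in\Omega_*^N$ and $\lambda\in(0,1]$, and fixed nonzero degrees. Suppose that every blow-up whose scale $s\ll\lambda$ is one of the lengths $|a_m-a_n|$ or $\rho(a_n)$ is balanced. This is the case, for instance, if $\lambda|\nabla W(a,d)|$ is bounded. Then, along a subsequence:
\begin{enumerate}
\item $\rho(a_n)\ge c\lambda$ for all $n$.
\item Every class $S$ of the relation $|a_m-a_n|\ll\lambda$ satisfies
\[
\Big(\sum_Sd_n\Big)^2=\sum_Sd_n^2,\qquad\sum_{m\ne n\in S}d_md_n\log|a_m-a_n|=O(1).
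\]
\item $|W|\le C\log(2/\lambda)$. If all $a_n$ are within $O(\lambda)$ of a fixed $b\in\Ob$, then $W=\pi\Gamma(\{1,\dots,N\},b)\log(1/\lambda)+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $s\,\p_nW$ is summed over the points arriving at $b\in\Pi$, their mutual logarithmic forces cancel, and the sum converges to $-2\pi F_b$. Thus a bound for $\lambda|\nabla W|$ implies the hypothesis.

We first prove (2) with $\lambda'=\min\{\lambda,\min_n\rho(a_n)\}$ in place of $\lambda$. A blow-up at a scale $s\ll\lambda'$ is planar, and balance gives
\[
0=2\sum_bb\cdot F_b=\sum_{b\ne b'}D_bD_{b'} .
\]
Call two pairs of distinct points of $S$ equivalent if their lengths are comparable and their distance is at most a constant times that length. The class of a pair of length $s$ consists exactly of the pairs with distinct finite limits in the corresponding blow-up. On this class, $\sum d_md_n=0$ and $\log|a_m-a_n|=\log s+O(1)$. Summing over the classes gives (2) for $\lambda'$.

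Suppose that $\lambda'\ll\lambda$. Blow up at scale $\lambda'$ about a point nearest to the boundary. The limit is a half-plane with no points on $\p\Pi$, and $D_0^2>0$ by what we have just proved. After a rigid motion, $\Pi$ is the upper half-plane. The vertical component of $\sum F_b$ is then
\[
\sigma\sum_{b,b'}D_bD_{b'}\frac{b_2+b_2'}{|b-\overline{b'}|^2}=\sigma\int_0^\infty\Big|\sum_bD_be^{i\xi b}\Big|^2d\xi\ne0 .
\]
This contradiction proves (1), and hence (2).

After the sums in (2) are removed from $W$, all the logarithms that remain in \eqref{green} and in $W$ have arguments between $c\lambda$ and $C$. In the last case of (3), the remaining distances $|a_m-a_n|$ are comparable to $\lambda$, and $H(a_m,a_n)=\sigma_b\log(1/\lambda)+O(1)$. This proves (3).
\end{proof}

Arguing by contradiction with $\lambda=(1+|\nabla W|)^{-1}$, we deduce that for fixed degrees and all $a\in\Omega_*^N$,
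\begin{equation}\label{Wbounds}
|W|\le C\log(2+|\nabla W|),\qquad 1+|\nabla W|\ge\frac c{\min_n\rho(a_n)} .
\end{equation}

\section{The point vortex system}

Put $q_n=\pi(\alpha_0d_n^2+i\beta d_n)$. Along solutions of \eqref{ode}, the speed $|\dot a|$ is comparable to $|\nabla W|$, and $\dot W=-\sum\re q_n|\dot a_n|^2$.

\begin{theorem}\label{odethm}
Let $a$ solve \eqref{ode} for $0<t\le t_0$ (outgoing case) or for $-t_0\le t<0$ (incoming case), and write $\tau=|t|$. Then $a(0)=\lim_{t\to0}a(t)$ exists, and $|a(t)-a(0)|\le C\tau^{2/5}$.

Let $S=\{n:a_n(0)=b\}$. Suppose that $|S|\ge2$, or that $S\ne\emptyset$ and $b\in\p\Omega$. Then
\begin{equation}\label{action}
\int_0^{t_0}\sum_{n\in S}|\dot a_n|^2\,d\tau=\infty .
\end{equation}
Moreover, $\Gamma(S,b)>0$ in the outgoing case and $\Gamma(S,b)<0$ in the incoming case.
\end{theorem}

We need the \L ojasiewicz inequality in the form due to Kurdyka-Parusi\'nski \cite{KP}; see also \cite{Ku}. \emph{If $\varphi$ is a semialgebraic $C^1$ function on a bounded open subset of $\R^n$, then there are $c>0$ and $\theta\in(0,1)$ such that $|\nabla\varphi|\ge c|\varphi|^\theta$ wherever $0<|\varphi|<c$.} The function need not extend to the closure of its domain.

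\begin{proof}
\emph{Step 1: limits.} The function $W$ is monotone. If it is unbounded, then \eqref{Wbounds} gives $\frac d{d\tau}|W|\le-ce^{c|W|}$ for small $\tau$, and so $|W|\le C\log(1/\tau)$. In either case, the integrals $A_k$ of $|\dot a|^2$ over $2^{-k-1}<\tau<2^{-k}$ (for large $k$) satisfy
\begin{equation}\label{dyadic}
\sum_{k\le m}A_k\le Cm .
\end{equation}
The length of the path over $\tau<2^{-m}$ is at most $\sum_{k\ge m}2^{-k/2}A_k^{1/2}$. This proves the first statement. We also see that $\tau|\dot a|^2$ is integrable.

Let $W_S$ be the renormalized energy of the subconfiguration $S$. Then $\p_nW_S=\p_nW+O(1)$ for $n\in S$.

\emph{Step 2: reduction of \eqref{action} to neutral clusters.} Suppose that \eqref{action} fails. Then $|a_n-b|\le C\sqrt\tau$ on $S$, and $\nabla W_S\in L^2$. If $b\in\p\Omega$, this contradicts \eqref{Wbounds}. So $b\in\Omega$. With all sums taken over $S$, define
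\[
D=\sum d_n,\quad q=\sum q_n,\quad x_S=\frac1q\sum q_na_n,\quad z_n=a_n-x_S,\quad r=|z|,
\]
and $U(z)=-\pi\sum_{m\ne n}d_md_n\log|z_m-z_n|$. We have $0<r\le C\sqrt\tau$, $\nabla U\in L^2$, and $\sum z_n\cdot\p_nU=-\pi\Gamma(S,b)$. Hence $\Gamma(S,b)=0$. Thus $U$ is invariant under dilations, and $q=\pi(\alpha_0D^2+i\beta D)$.

\emph{Step 3: removal of the external field.} By the formula for $W$,
\[
q_n\dot a_n=-\p_nU(z)+d_nF(t)+O(r),\qquad n\in S,
\]
where
\[
F=2\pi\Big(\nabla\psi_0(x_S)-D\nabla_xH(x_S,x_S)-\sum_{m\notin S}d_m\nabla_xG(x_S,a_m)\Big).
\]
This field is bounded, and $|\dot F|\le C|\dot a|$. Summation gives $q\dot x_S=DF+O(r)$. Since $d_nq-q_nD=\pi\alpha_0Dd_n(D-d_n)$, we obtain
\[
q_n\dot z_n=-\p_nU(z)+2\pi\bar\gamma\,d_n(D-d_n)+O(r),\qquad\bar\gamma:=\frac{\alpha_0DF}{2q}.
\]
Now set $\hat z_n=z_n+\gamma z_n^2$ and
\[
\hat U(z,\gamma)=U(\hat z)=U(z)-\pi\sum_{m\ne n}d_md_n\log|1+\gamma(z_m+z_n)| .
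\]
Then $\p_n\hat U=\p_nU-2\pi\bar\gamma d_n(D-d_n)+O(r)$, and therefore
\[
q_n\dot z_n=-\p_n\hat U+O(r).
\]
Let $v=|(\nabla U)(\hat z)|$. It is comparable to $|\nabla_z\hat U|$ and belongs to $L^2$. Also $|\dot z|\le C(v+r)$ and $|\nabla_\gamma\hat U|\le Cr^2v$. Consequently
\[
\frac d{dt}\hat U=-\sum\re(q_n^{-1})|\p_n\hat U|^2+O(rv+r^2v|\dot a|).
\]
The right hand side is integrable, because $r^2|\dot a|^2\le C\tau|\dot a|^2$. So $\hat U$ has a finite limit $U_0$.

\emph{Step 4: the \L ojasiewicz argument.} Let $Y=U_0-\hat U$ in the outgoing case and $Y=\hat U-U_0$ in the incoming case. For large $C_1$, the function
\[
Z(\tau)=Y(\tau)+C_1\int_0^\tau r^2\,(1+\tau'|\dot a|^2)\,d\tau'
\]
satisfies $Z(0)=0$ and $Z'\ge c(v^2+r^2)\ge c|\dot z|^2$. By the Cauchy-Schwarz inequality, $r^2\le C\tau Z$. As $Z$ is increasing, the integral in its definition is at most $C\tau Z$. Thus $0<Z/2\le Y\le Z$ for small $\tau$.

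The function $e^{U/\pi}-e^{U_0/\pi}$ is rational on the set of configurations of distinct points with norm less than $2$. Apply the \L ojasiewicz inequality at $\hat z/r$. By dilation invariance it gives $rv\ge cY^\theta$. Hence
\[
(Z^{1-\theta})'\ge cZ^{-\theta}v|\dot z|\ge c\frac{|\dot z|}r\ge c|(\log r)'| .
\]
So $\log r$ is bounded as $\tau\to0$. This is absurd, and \eqref{action} follows.

\emph{Step 5: the sign.} We have $\dot W_S=-\sum_S\re q_n|\dot a_n|^2+O(|\dot a|)$. By \eqref{action}, as $\tau\to0$, $W_S\to+\infty$ in the outgoing case and $W_S\to-\infty$ in the incoming case.

By \eqref{dyadic}, the numbers $\sum_{k\ge m}2^{-(k-m)/2}A_k$ have bounded Ces\`aro means, so they are bounded along a sequence of indices $m$. For these $m$, put $\lambda=2^{-m/2}$. There is a time with $\tau\in(\lambda^2/2,\lambda^2)$ at which $|\dot a|\le C/\lambda$, and at this time $|a-a(0)|\le C\lambda$. Lemma \ref{cluster} gives $W_S=\pi\Gamma(S,b)\log(1/\lambda)+O(1)$ along a subsequence. The sign of $\Gamma(S,b)$ follows.
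\end{proof}

The next proof adapts a volume argument that is classical for Hamiltonian point vortices; see \cite{DP}.

\begin{lemma}\label{generic}
In the Neumann case with $d^0\in\{\pm1\}^N$, almost every $a^0$ is regular. If $N\le5$, every $a^0$ is regular.
\end{lemma}

\begin{proof}
An interior collision of $n$ vortices of degree $\pm1$ has $D^2<n$ and $D\equiv n\pmod 2$. So $|D|\le1$ if $n\le5$.

For general $N$, write \eqref{ode} as $\dot a=\mathcal Z(a)$. Since $H(x,x)=\log(1-|\Phi|^2)-\log|\Phi'|$ and $G$ is harmonic off the diagonal,
\[
\div\mathcal Z=4\pi\sum_n\re(q_n^{-1})\frac{|\Phi'(a_n)|^2}{(1-|\Phi(a_n)|^2)^2}\ge c\sum_n\rho(a_n)^{-2}.
\]
Hence the Jacobian $\mathcal J_t=\exp\int_0^t\div\mathcal Z$ of the flow is at least $1$. Let $T=T(a^0)$ be the maximal time. If $0\le\varphi\in L^1(\Omega^N)$, a change of variables and Fubini's theorem give
\begin{equation}\label{fubini}
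\int_0^T\varphi(a(t))\mathcal J_t\,dt<\infty\quad\text{for almost every $a^0$ with $T<\infty$}.
\end{equation}

There are four possibilities for $a(T)$. In the first three, the only degeneracy is (A) one vortex on the boundary, (B) one coinciding interior pair, or (C) two vortices at distinct boundary points. Otherwise $a(T)$ lies in a fixed compact set $\Sigma$ whose $r$-neighborhood has volume $O(r^3)$.

Let $\tau=T-t$. In the last case, $\varphi=\dist(\cdot,\Sigma)^{-5/2}$ is integrable and $\varphi(a(t))\ge c/\tau$. By \eqref{fubini}, this case occurs on a null set. For a vortex that approaches the boundary alone, $W-\pi\log\rho(a_n)$ is smooth in $a_n$, so
\begin{equation}\label{exit}
\rho(a_n)\frac d{dt}\rho(a_n)=-\pi\re(q_n^{-1})+O(\rho(a_n)).
\end{equation}
Thus $\rho(a_n)\le C\sqrt\tau$ and $\mathcal J_t\ge c\tau^{-c}$. Taking $\varphi=(\rho(a_m)+\rho(a_n))^{-\theta}$ for all rational $\theta\in(0,2)$, we see that (C) also occurs on a null set.

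In case (A), the field $\rho(a_n)\mathcal Z$ is smooth up to $\{\rho(a_n)=0\}$ and transversal to it by \eqref{exit}. In case (B), say with $a_1(T)=a_2(T)$, we have $d_1=-d_2$ and $q_2=\bar q_1$. Use the coordinates $a_1-a_2=re^{i\vartheta}$, $(q_1a_1+q_2a_2)/(q_1+q_2)$, and $a_3,\dots,a_N$. The only singular term in the equations is the one in
\[
\frac d{dt}(re^{i\vartheta})=-4\pi\re(q_1^{-1})\frac{e^{i\vartheta}}r+\text{smooth terms}.
\]
So $r\mathcal Z$ is smooth up to $\{r=0\}$ and transversal to it.

In both cases the corresponding initial data form an open set, on which the map to the surviving positions is a submersion. Preimages of null sets under submersions are null. The claim follows by induction on $N$.
\end{proof}

\section{Strong convergence}

In this section there is no time variable. We consider maps $u\in C^\infty(\Ob;\C)$ that satisfy the boundary condition and
\begin{equation}\label{static}
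E_\e(u)\le ML,\qquad\|f\|_2\le L^3 .
\end{equation}
Let $\B=\{|w|\ge\eta\}$, where $\eta\in(0,\frac14)$ is a small constant depending only on $\Omega$. The first lemma follows the methods of \cite{BBH,St,Se}.

\begin{lemma}\label{bad}
We have $|u|\le2$, and $\int_{B_{\e^{1/4}}(x)}e\ge cL$ for every $x\in\B$. The set $\B$ is covered by at most $C$ balls of radius $\e$ centered in $\B$, and $\|\nabla u\|_{L^4(\B)}\le C\e^{-1/2}$. In the Dirichlet case, $\dist(\B,\p\Omega)\gg\e$.
\end{lemma}

\begin{proof}
By Kato's inequality, $(|u|-1)_+\le z$, where $-\Delta z+\e^{-2}z=|f|$ with the homogeneous boundary condition. We have $\|z\|_\infty^2\le C\|z\|_2\|z\|_{H^2}\le C\e^2\|f\|_2^2$, so $|u|\le2$. By elliptic estimates, $u(x+\e\,\cdot)$ is bounded in $H^2$ on unit balls, up to the boundary. Hence $\|\nabla u\|_{L^4(B_\e(x))}\le C\e^{-1/2}$, and $\int_{B_{\e/2}(x)}P\ge c$ for $x\in\B$.

We claim that, for $x_0\in\Ob$ and small $r$,
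\begin{equation}\label{poho}
\int_{B_r(x_0)}P\le C\int_{B_{2r}(x_0)\setminus B_r(x_0)}e+CrL^4 .
\end{equation}
Test $\div\T=(f,\nabla u)$ with $X=\chi(x)(x-y)$, where $\chi$ is a cut-off function between the two balls, and use $\operatorname{tr}\T=-2P$. It suffices to choose $y$ within $Cr$ of $x_0$ so that $\T(X,\nu)\ge-Cr$ on $\p\Omega$. If $\rho(x_0)\ge2r$, take $y=x_0$. Otherwise take $y=x_1-\sigma r\nu(x_1)$, where $x_1$ is the boundary point nearest to $x_0$. Then $\sigma X\cdot\nu\ge r\chi/2$. In the Neumann case, $\T(X,\nu)=-e\,X\cdot\nu\ge0$. In the Dirichlet case,
\begin{equation}\label{bdry}
\T(X,\nu)=\tfrac12(X\cdot\nu)\big(|\p_\nu u|^2-|g'|^2\big)+(X\cdot i\nu)(g',\p_\nu u),
\end{equation}
which is at least $-Cr$. This proves \eqref{poho}.

Averaging \eqref{poho} over dyadic radii between $\e^\theta$ and $\e^{\theta/2}$ gives
\[
\int_{B_{\e^\theta}(x_0)}P\le\frac CL\int_{B_{\e^{\theta/2}}(x_0)}e+o(1),\qquad\theta=\tfrac12,\ \tfrac15 .
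\]
The case $\theta=\frac12$ gives the lower bound for the energy. So $\B$ is covered by $C$ balls of radius $2\e^{1/4}$. The case $\theta=\frac15$ bounds $\int P$ on a neighborhood of each of them. Hence an $\e$-separated subset of $\B$ has at most $C$ points.

In the Dirichlet case, use \eqref{bdry} with a fixed field $X$ extending $\nu$. This gives $\int_{\p\Omega}|\p_\nu u|^2\le CL^4$. If $\rho(x)=O(\e)$, a subsequence of $u(x+\e\,\cdot)$ therefore converges to a bounded solution of $\Delta v+(1-|v|^2)v=0$ in a half-plane, with a constant unit boundary value and zero normal derivative. Its extension by that constant is an entire solution, hence analytic, hence constant. So $x\notin\B$.
\end{proof}

Let $\PP$ be the orthogonal projection of $L^2(\Omega;\R^2)$ onto $\nabla H_0^1$ in the Dirichlet case and onto $\nabla H^1$ in the Neumann case. It is bounded on $L^4$ and $L^{4/3}$. We define the \emph{phase} $\phi$ by $\nabla\phi=\PP j$, with mean zero in the Neumann case. It solves $\Delta\phi=(iu,f)$ with the homogeneous boundary condition. Next, put
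\[
\hj=\frac j{\max\{|u|,\frac12\}^2},\qquad\omega=\frac{\curl\hj}{2\pi},\qquad\psi=\psi_0-\int_\Omega G(\cdot,y)\omega(y)\,dy .
\]
As $\pi\omega$ is the Jacobian of $u/\max\{|u|,\frac12\}$, it is supported in $\B$, and $\|\omega\|_s\le C\e^{2/s-2}$ for $1\le s\le2$. Since $\Omega$ is simply connected, $\hj-\PP\hj=\nabla^\perp\psi$. Thus we have the Hodge decomposition
\begin{equation}\label{hodge}
\hj=\nabla^\perp\psi+\nabla\phi+R,\qquad R=\PP(\hj-j).
\end{equation}

\begin{lemma}\label{errors}
We have $\|\hj-j\|_{4/3}+\|R\|_{4/3}\le C\e^{1/2}$ and
\[
\|R\|_2+\|\nabla w\|_2+\e^{-1}\|w\|_2+\big\|e-\tfrac12|\hj|^2\big\|_1\le C .
\]
In particular, $J-\pi\omega\to0$ against admissible test functions.
\end{lemma}

\begin{proof}
By \eqref{green} and the Hardy-Littlewood-Sobolev inequality, $\|\nabla\psi\|_4\le C\e^{-1/2}$. Also $\|\nabla\phi\|_4\le CL^3$. Outside $\B$, we have $\hj-j=w\hj$. So \eqref{hodge} gives $\|\hj\|_4\le C\e^{-1/2}+C_\Omega\eta\|\hj\|_4$. For small $\eta$, it follows that $\|\hj\|_4\le C\e^{-1/2}$.

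Outside $\B$, we also have $|\nabla u|^2=|\nabla w|^2/4|u|^2+|u|^2|\hj|^2$. Multiply the equation
\begin{equation}\label{modulus}
-\Delta w+2\e^{-2}|u|^2w=2|\nabla u|^2+2(u,f)
\end{equation}
by $w$ and integrate. The integrals over $\B$ are bounded, and so
\[
\|\nabla w\|_2^2+\e^{-2}\|w\|_2^2\le C+C\|w\|_2\big(\|\hj\|_4^2+\|f\|_2\big)\le C+C\e^{-1}\|w\|_2 .
\]
This bounds the left hand side. The bounds for $e-\frac12|\hj|^2$ and $\|\hj-j\|_{4/3}$ follow from H\"older's inequality. The bound for $\|R\|_2$ follows by interpolation between $L^{4/3}$ and $L^4$. Finally, $2(J-\pi\omega)=\curl(j-\hj)$, and $j=\hj$ on a Dirichlet boundary.
\end{proof}

\begin{lemma}\label{strong}
Consider a sequence satisfying \eqref{static}, and balls $B_{2s}(x_0)$ disjoint from $\B$ with $\rho(x_0)\ge2s$. If $s\gg\e$ and $s^{1/2}\|\nabla\phi\|_4\to0$, then
\[
\int_{B_s(x_0)}\left(|\nabla u-iu\nabla^\perp\psi|^2+P\right)\to0 .
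\]
\end{lemma}

\begin{proof}
Rescale to $s=1$, which replaces $\e$ by $\e'=\e/s$. Then $\nabla\psi$ is bounded on $B_{7/4}$ and $\nabla\phi\to0$ in $L^4$. The remainder $R$ is bounded in $L^2$ and tends to $0$ in $L^{4/3}$.

On $B_2$ we have $\hj=\nabla\vartheta$ with $\div((1-w)\nabla\vartheta)=\div\nabla\phi$. Since $|w|\le\eta$ is small, the interior Calder\'on-Zygmund estimate bounds $\hj$ in $L^4(B_{3/2})$. By interpolation, $\hj-\nabla^\perp\psi\to0$ in $L^2(B_{3/2})$. Testing \eqref{modulus} with $\chi^2w$ for a cut-off function $\chi$, and using $\|w\|_2\le C\e'$, we find
\[
\int_{B_1}\left(|\nabla w|^2+(w/\e')^2\right)\le C\e'+C\e L^3\to0 .
\]
It remains to note that $\nabla u=iu\hj+\frac u{|u|}\nabla|u|$.
\end{proof}

We conclude with an expansion of the energy along a sequence satisfying \eqref{static}. After passing to a subsequence and merging balls, we may cover $\B$ by a fixed number of balls of radius $C\e$ with mutual distances $\gg\e$. Each of them is at distance either $O(\e)$ or $\gg\e$ from $\p\Omega$.

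Balls of the first kind occur only in the Neumann case. For $y$ in such a ball, \eqref{green} gives $|G(x,y)|\le C+\log_+(\e/|x-y|)$. On a ball of the second kind, $\int\omega$ is the degree of $u$, which we may assume to be constant along the sequence. We call the ball a \emph{core} if this degree is nonzero. Let $a_n$ and $d_n$ be the centers and degrees of the cores.

On the product of two distinct balls of the second kind, $G$ has bounded oscillation. On the square of one with center $x_0$, it equals $L+H(x_0,x_0)-\log(|x-y|/\e)+O(1)$. Thus, if $\omega'$ is the restriction of $\omega$ to any subfamily of the balls and $S$ is the set of cores in it, the bounds for $\omega$ give
\begin{equation}\label{subfamily}
\frac12\Big\|\nabla\!\int G(\cdot,y)\omega'(y)\,dy\Big\|_2^2=\pi\iint G\,\omega'\otimes\omega'=\pi L\sum_Sd_n^2+W_S+O(1).
\end{equation}
Since $\nabla^\perp\psi$ is orthogonal to $\nabla\phi+R$, Lemma \ref{errors} now yields
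\begin{equation}\label{expansion}
E_\e(u)=\pi L\sum_nd_n^2+W(a,d)+O\big(1+\|\nabla\phi\|_2^2\big).
\end{equation}

\section{Quantization of the energy}

We return to solutions of \eqref{cgl}. For $t>0$, define
\[
\Lambda(t)=\Big(1+\D(t)+\frac1h\int_t^{t+h}\D\Big)^{1/2},\qquad\E(t)=\dist(E(t),\pi L\Z).
\]
We have $\|f(t)\|_2\le C\sqrt L\,\Lambda(t)$, so $u(t)$ satisfies \eqref{static} whenever $\Lambda(t)\le L^2$. Also $\int_t^{t+h}\sqrt\D\le h\Lambda(t)$. Let $t_\e=0$ if \eqref{nophase} holds, and $t_\e=L^{-1/2}$ otherwise.

\begin{lemma}\label{phase}
There are positive numbers $\kappa_\e\to0$ such that, if $\Lambda=\Lambda(t)\le L^2$, then
\begin{align}
\|\nabla\phi(t)\|_4&\le C\Lambda L^{-1/2}, \label{phase1}\\
\|\nabla\phi(t)\|_2^2&\le C\kappa_\e^{2/3}L^{-1/3}\Lambda^{4/3}\qquad\text{provided that } t>t_\e . \label{phase2}
\end{align}
\end{lemma}

\begin{proof}
Let $\|\xi\|_{(s)}=\|(-\Delta)^{s/2}\xi\|_2$, where $\Delta$ carries the homogeneous boundary condition and acts on functions of mean zero in the Neumann case. This norm controls the $H^s$ norm. For a finite sum $\xi$ of eigenfunctions, put $y=\int j\cdot\nabla\xi=\int\nabla\phi\cdot\nabla\xi$. By \eqref{mass},
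\begin{equation}\label{y}
y=-\alpha\int(iu,u_t)\xi+\frac\beta2\frac d{dt}\int w\xi .
\end{equation}
By \eqref{current} and \eqref{basic}, $|\dot y|\le CL\sqrt\D\,\|\xi\|_{C^2}$. Averaging \eqref{y} over $[t,t+h]$, we obtain
\[
|y(t)|\le C\Lambda L^{-1/2}\|\xi\|_4+C\big(hL\Lambda+\e\sqrt L/h\big)\|\xi\|_{C^2}.
\]
If $\xi$ involves only eigenvalues up to $L^4$, then $\|\xi\|_{C^2}\le CL^7\|\xi\|_{(1/2)}$. As $H^{1/2}\subset L^4$, we get $|y(t)|\le C\Lambda L^{-1/2}\|\xi\|_{(1/2)}$. By duality, this bounds the low frequencies of $\phi(t)$ in $\|\cdot\|_{(3/2)}$. The remaining frequencies have norm at most $L^{-1}\|\Delta\phi\|_2\le2L^{-1}\|f\|_2$. Therefore
\begin{equation}\label{threehalves}
\|\phi(t)\|_{(3/2)}\le C\Lambda L^{-1/2},
\end{equation}
which implies \eqref{phase1}.

Now fix one eigenfunction $\xi$, with eigenvalue $\lambda>0$. In the Dirichlet case, let $X=\nabla\xi$. In the Neumann case, let $X=\chi(\rho/h)\nabla\xi$, where $\chi$ vanishes near $0$ and equals $1$ on $[1,\infty)$. Since $\p_\nu\xi=0$ in the latter case, we always have
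\[
\|X-\nabla\xi\|_4+\|\div X+\lambda\xi\|_4\le Ch^{1/4},\qquad\|X\|_{C^1}\le C/h .
\]
Let $\tilde y=\int j\cdot X=y+O(h^{1/4}\sqrt L)$. Equations \eqref{current} and \eqref{y} give
\[
\frac{d\tilde y}{dt}+\frac\lambda\alpha\tilde y=2\int X\cdot V+\frac{\lambda\beta}{2\alpha}\frac d{dt}\int w\xi+O\big(h^{1/4}(\|u_t\|_2+L^{3/2})\big).
\]
On any interval of length at most $\alpha$, we have $\int\sqrt\D\le\sqrt{\alpha ML}\le C$. By Lemma \ref{velocity}, the integral of the right hand side over such an interval is bounded. Use Duhamel's formula, and integrate by parts on consecutive intervals of length $\alpha$. This gives
\[
|y(t)|\le e^{-\lambda t/\alpha}|y(0)|+C_\xi .
\]
Thus each Fourier coefficient of $\phi(t)/\sqrt L$ tends to $0$, uniformly for $t>t_\e$. By \eqref{basic}, these functions are bounded in $W^{1,4/3}$, which embeds compactly in $L^2$. Hence $\|\phi(t)\|_2\le\kappa_\e\sqrt L$ for $t>t_\e$, with $\kappa_\e\to0$. Interpolation with \eqref{threehalves} proves \eqref{phase2}.
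\end{proof}

The following is the central estimate.

\begin{theorem}\label{gap}
There is a constant $C$ such that, for small $\e$ and all $t>0$ with $\Lambda(t)\le L^2$,
\begin{equation}\label{gapineq}
\E(t)\le C\log(2\Lambda(t))+C\|\nabla\phi(t)\|_2^2 .
\end{equation}
If $\Lambda(t)$ is bounded along a sequence $\e\to0$, then along a subsequence
\begin{equation}\label{atoms}
\frac{e(u(t))}L\to\pi\sum_bD_b^2\delta_b,\qquad J(u(t))\to\pi\sum_bD_b\delta_b,
\end{equation}
for finitely many distinct points $b\in\Omega$ and nonzero integers $D_b$.
\end{theorem}

\begin{proof}
Take any sequence $(\e,t)$ with $\e\to0$ and $\Lambda=\Lambda(t)\le L^2$. Let $(a,d)$ describe the cores of $u(t)$. We show that every blow-up at a scale $\e\ll s\ll\Lambda^{-2}$ is balanced.

Let $x_0$ be its center, and write $\tilde u(t',x)=u(t',x_0+sx)$. The rescaled sets $\B$ accumulate at only finitely many points of $\overline\Pi$. Away from these, $s\nabla\psi(x_0+s\,\cdot)\to\nabla\Psi$ locally uniformly in $\Pi$, with $\Psi$ as in \eqref{Psi}. Indeed, balls of degree zero contribute nothing in the limit, and neither do balls at a Neumann boundary.

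Fix $b\in\Pi$. Let $\tilde X$ be constant near $b$ and supported in a small disk about $b$ whose closure contains no other accumulation point. Choose a cut-off function $\chi\ge0$, compactly supported in the punctured disk, with $\chi=1$ on the support of $\nabla\tilde X$. By \eqref{phase1}, $s^{1/2}\|\nabla\phi\|_4\to0$. So by Lemma \ref{strong}, a subsequence of $\tilde u(t)$ converges strongly in $H^1$ on the support of $\chi$, and its potential energy there tends to $0$. The limit $u_*$ satisfies $|u_*|=1$ and $\nabla u_*=iu_*\nabla^\perp\Psi$. With $X=\tilde X((\cdot-x_0)/s)$, formula \eqref{force} gives
\begin{equation}\label{limitforce}
s\int\T(u(t')):\nabla X\to2\pi F_b\cdot\tilde X(b)
\end{equation}
for $t'=t$. If $s\le L^{-4}$, the left hand side is at most $Cs\|f\|_2\sqrt L\to0$, and so $F_b=0$.

Suppose that $s\ge L^{-4}$. As in \cite{KMMS2}, the local energy identity carries strong convergence to nearby times. For $t'\in[t,t+h]$, by \eqref{energy} and \eqref{basic},
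\[
\|\tilde u(t')-\tilde u(t)\|_2+\left(\int\chi\,e_{\e/s}(\tilde u(t'))-\int\chi\,e_{\e/s}(\tilde u(t))\right)_+\le\frac{ChL\Lambda}s\le ChL^7\to0 .
\]
Hence, for any choice of such times $t'$, we have $\tilde u(t')\to u_*$ in $L^2$ on the support of $\chi$, and $\limsup\int\chi e_{\e/s}(\tilde u(t'))\le\frac12\int\chi|\nabla u_*|^2$. The convergence is therefore strong, and the potential energy tends to $0$. So \eqref{limitforce} holds uniformly for $t'\in[t,t+h]$. On the other hand, \eqref{stress}, \eqref{basic}, and Lemma \ref{velocity} give
\[
\frac sh\left|\int_t^{t+h}\!\!\int\T:\nabla X\right|=\frac sh\left|\int_t^{t+h}\!\!\int X\cdot(\alpha p+\beta V)\right|\le Cs\Lambda+Ch\to0 .
\]
Again $F_b=0$.

We may thus apply Lemma \ref{cluster} with $\lambda=\Lambda^{-2}$. It gives $|W(a,d)|\le C\log(2\Lambda)$. By \eqref{expansion}, every sequence has a subsequence along which \eqref{gapineq} holds with some constant. A uniform constant follows by contradiction.

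Now let $\Lambda$ be bounded. By Lemma \ref{cluster}, the classes $S$ converge to distinct interior points $b$, with $D_b^2=\sum_Sd_n^2>0$ and $W_S=O(1)$. The convergence of $J$ follows from Lemma \ref{errors}. By that lemma and \eqref{phase1}, $\|e-\frac12|\nabla\psi|^2\|_1\le C\sqrt L$. By \eqref{subfamily}, the part of $\psi$ generated by $S$ has energy $\pi D_b^2L+O(1)$, and its gradient is bounded away from $b$. The part generated by the balls that are not cores has bounded energy. This proves \eqref{atoms}.
\end{proof}

\section{Continuous vortex motion}

A collision dissipates an energy of order $L$, so $\D$ is not bounded in $L^1$. By Lemma \ref{velocity}, however, the displacement of the vortices is governed by $\sqrt\D$.

\begin{lemma}\label{holder}
For all sufficiently large $A$, independently of $\e$,
\begin{equation}\label{measure}
|\{t>t_\e:\E(t)\ge A\}|\le CA^{-3}+C\kappa_\e .
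\end{equation}
Moreover, for $t_\e\le t_1<t_2\le t_1+1$,
\begin{equation}\label{sqrtD}
\int_{t_1}^{t_2}\sqrt\D\,dt\le C(t_2-t_1)^{1/3}+C\sqrt{\kappa_\e}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A\le\lambda\le\pi L/2$. The function $E$ is continuous and nonincreasing, with values in $[0,ML]$. So $\{t>t_\e:\lambda\le\E\le2\lambda\}$ is a union of at most $C$ intervals $I$, each with $\int_I\D\le\lambda$. On such an interval, either $\Lambda>L^2$, or \eqref{gapineq} and \eqref{phase2} apply. In both cases
\[
\Lambda^2-1\ge c\min\{\lambda^4,\ \kappa_\e^{-1}L^{1/2}\lambda^{3/2}\}.
\]
The integral of $\Lambda^2-1$ over $\{t:[t,t+h]\subset I\}$ is at most $2\lambda$. Since $h\le\lambda^{-3}$, it follows that
\[
|I|\le\frac C{\lambda^3}+\frac{C\kappa_\e}{\sqrt{\lambda L}},\qquad\int_I\sqrt\D\le\sqrt{\lambda|I|}\le\frac C\lambda+C\sqrt{\kappa_\e}\Big(\frac\lambda L\Big)^{1/4}.
\]
Summing over $\lambda=2^kA$ gives \eqref{measure}, and bounds the integral of $\sqrt\D$ over the same set by $C/A+C\sqrt{\kappa_\e}$. The integral of $\D$ over $\{\E\le A\}$ is at most $CA$, so this set contributes at most $C\sqrt{A(t_2-t_1)}$ to \eqref{sqrtD}. Choose $A=C(t_2-t_1)^{-1/3}$.
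\end{proof}

We now choose the subsequence in Theorem \ref{main}. By Helly's theorem, we may assume that $E(t)/\pi L\to Q(t)$ for all $t$, with $Q$ nonincreasing. By \eqref{measure}, every fixed interval contains, for small $\e$, a time at which $\E$ is bounded independently of $\e$. So $Q$ is an integer at each point of continuity. Let $T_1<\dots<T_k$ be its positive jump times and $Q_l$ its value on $I_l$. Then $k\le M/\pi$.

Given $[t_1,t_2]\subset I_l$, choose times with bounded $\E$ slightly before $t_1$ and slightly after $t_2$. At these times the multiple of $\pi L$ nearest to $E$ is $\pi Q_lL$. By monotonicity,
\begin{equation}\label{bounded}
\sup_{[t_1,t_2]}|E-\pi Q_lL|\le C,\qquad\int_{t_1}^{t_2}\Lambda^2\,dt\le C .
\end{equation}

For admissible $\zeta$, we have $|\int\zeta J|\le C\|\zeta\|_{C^1}$ by \eqref{JS}, and $\frac d{dt}\int\zeta J=-\int\nabla^\perp\zeta\cdot V$. Lemmas \ref{velocity} and \ref{holder} and the Arzel\`a-Ascoli argument give a subsequence with $J(u(t))\to J_*(t)$ locally uniformly in $(0,\infty)$. The limit is continuous, \emph{including at the times $T_l$}. Under \eqref{nophase}, the same is true in $[0,\infty)$.

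For $\xi\in C^1(\Ob)$, identity \eqref{energy} gives
\begin{equation}\label{energyflux}
\left|\frac d{dt}\int\xi\,\frac eL\right|\le\|\xi\|_\infty\frac\D L+C\|\nabla\xi\|_\infty\sqrt\D .
\end{equation}
By \eqref{bounded}, we may thus assume that $e(u(t))/L\to\mu(t)$ locally uniformly in each $I_l$, with $\mu$ weakly* continuous. We may also assume that $\sqrt\D$ converges weakly in $L^2_{\mathrm{loc}}(I_l)$ to a function $\Theta$.

By \eqref{bounded} and Fatou's lemma, $\liminf\Lambda(t)<\infty$ for almost every $t$. At these times, $\mu(t)$ and $J_*(t)$ have the form \eqref{atoms}. By continuity, for every $t\in I_l$, the measure $\mu(t)/\pi$ is a sum of $Q_l$ unit Dirac masses in $\Ob$, not necessarily at distinct points.

\section{The motion law}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $l$, and let $N$ be the largest number of distinct atoms of $\mu(t)$ for $t\in I_l$. By continuity and maximality, the set of times with $N$ atoms is open. On this set the atoms move continuously and have locally constant masses. They lie in $\Omega$ at almost every time. So the set of times with $N$ atoms, all in $\Omega$, is open and nonempty. Let $I$ be one of its components. By \eqref{atoms} and the continuity of $J_*$, the convergence \eqref{conv} holds on $I$, with a continuous curve $a:I\to\Omega_*^N$ and constant nonzero degrees.

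\emph{Step 1: convergence of the stress.} Let $[t_1,t_2]\times K\subset I\times\Omega$ be compact and disjoint from the trajectories. The energy in a neighborhood of $K$ is $o(L)$, uniformly on $[t_1,t_2]$. By Lemma \ref{bad}, $\B$ stays at a fixed distance from $K$ whenever $\Lambda\le L^2$.

Consider times $t'\to t$ in $[t_1,t_2]$ with $\Lambda(t')\le L^{1/4}$. Then $\omega(t')$ is bounded in $L^1$, and it converges to $\sum d_n\delta_{a_n(t)}$ against admissible functions. Since $G$ vanishes on a Neumann boundary, in both cases $\nabla^\perp\psi(t')\to j_*(t)$ uniformly on $K$. By \eqref{phase1} and Lemma \ref{strong},
\[
\int_K\left(|\nabla u-iuj_*|^2+P\right)\to0
\]
uniformly over such times.

The other times form a set of measure at most $CL^{-1/2}$ by \eqref{bounded}. At these times, $\int_Ke\le C+C\Lambda^2/L$. This follows from \eqref{hodge}, Lemma \ref{errors}, and \eqref{phase1} if $\Lambda\le L^2$, and it is trivial otherwise. Using \eqref{bounded} again, we conclude that
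\[
\int_{t_1}^{t_2}\!\!\int_K\left(|\nabla u-iuj_*|^2+P\right)\to0 .
\]
In particular, $\T\to\T[j_*]$ in $L^1([t_1,t_2]\times K)$.

\emph{Step 2: the ODE.} We use the test functions of \cite{Miot,KMMS1}. Let $[t_1,t_2]\subset I$ be so short that $a_n$ stays in a ball $B_{r/2}(x_0)$, while $B_{3r}(x_0)$ meets neither the other trajectories nor $\p\Omega$. Let $\chi$ be a cut-off function between $B_r(x_0)$ and $B_{2r}(x_0)$. For a unit vector $\mathbf v$, put
\[
\xi=\chi\,\mathbf v\cdot(x-x_0),\qquad\zeta=\chi\,\mathbf v\cdot i(x-x_0),\qquad X=\nabla^\perp\zeta .
\]
Then $X=\nabla\xi=\mathbf v$ in $B_r(x_0)$. By \eqref{stress}--\eqref{energy},
\[
\frac d{dt}\int(\alpha\xi e+\beta\zeta J)=-\alpha^2\int\xi|u_t|^2+\alpha\int(X-\nabla\xi)\cdot p+\int\T:\nabla X .
\]
Integrate over $[t_1,t_2]$. By \eqref{bounded} and Step 1, the first two terms on the right contribute $O(\alpha)$ and $O(\sqrt\alpha)$. With \eqref{force}, the limit is
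\[
\mathbf v\cdot q_n\big(a_n(t_2)-a_n(t_1)\big)=-\int_{t_1}^{t_2}\mathbf v\cdot\p_nW\,dt .
\]
So $a$ solves \eqref{ode} on $I$. Since $\|\nabla\xi\|_\infty$ is bounded independently of $r$, inequality \eqref{energyflux} also gives $|\dot a_n|\le C\Theta$ almost everywhere in $I$.

\emph{Step 3: $I=I_l$.} Suppose that $I$ has an end point $t_*\in I_l$. Then $\dot a$ is square integrable near $t_*$. By Theorem \ref{odethm}, the limits $a_n(t_*)$ are distinct interior points. So $\mu(t_*)$ has $N$ atoms, all in $\Omega$, which contradicts the choice of $I$. This proves (1).

\emph{Step 4: the singular times.} The one-sided limits exist by Theorem \ref{odethm}. The continuity of $J_*$ at $T_l$ gives $\sum_{S^+}d_n=D$ whenever $\sigma_b\ne-1$. Hence in all cases \eqref{rules} says that $\Gamma(S^-,b)\le0\le\Gamma(S^+,b)$. For an empty set or a single interior vortex, $\Gamma=0$. Otherwise Theorem \ref{odethm} gives the strict inequality. This proves (2). Statement (3) follows from the convergence and continuity of the Jacobians at $t=0$.
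\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Consider any subsequence given by Theorem \ref{main}. By Theorem \ref{odethm}, a group leaving an interior point with total degree $\pm1$ is a single vortex. A group leaving any point with total degree $0$ is empty, and so is any group leaving a Neumann boundary.

Together with Theorem \ref{main}(3), this shows that the trajectories on $I_0$ solve \eqref{ode} with initial data $(a^0,d^0)$. The time $T_1$ cannot exceed the maximal time of this solution. It cannot be smaller either, since all vortices would then continue unchanged and $Q_1=Q_0$. If $T_1<\infty$, regularity and the same observations show that the configuration leaving $T_1$ is the one prescribed by the annihilation flow. By induction, the limit is the annihilation flow. As it does not depend on the subsequence, the entire family converges. The last statements are Lemma \ref{generic}.
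\end{proof}

\section{Comments on the Landau-Lifshitz-Gilbert equation}

The main theorem of \cite{KMMS2} concerns maps into $\mathbb S^2$, and our results do not cover that case. The identities \eqref{mass}--\eqref{energy} have analogues there, but Lemma \ref{bad} does not. A harmonic bubble carries bounded energy, so the energy released in one collision could in principle produce an unbounded number of them. To continue the micromagnetic motion law through collisions by the present method, one would first have to bound this number.

\end{document}
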